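\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\vect}{vec}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}

\begin{document}

\title[Hyperbolic three-manifolds with mean convex boundary]{Global structure theory of hyperbolic three-manifolds with mean convex boundary}
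\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness theorems for negative Einstein metrics on compact three-manifolds with boundary. A hyperbolic metric with strictly mean convex boundary is determined by the boundary tensor $H^2g^\intercal$. Unless the manifold is a handlebody, every Riemannian metric on the boundary arises in this way, and Anderson's boundary value problem has a solution for every conformal class and every mean curvature function $0<H<2$. On handlebodies, existence can fail only through degeneration to a flat metric. No genericity, convexity or smallness is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A convex cocompact hyperbolic three-manifold is determined by its topology and its conformal structure at infinity, and every conformal structure occurs. This theorem, which rests on work of Ahlfors, Bers and Marden \cite{AB, Bers, Marden}, is the model for the boundary value theory of Einstein metrics. For a boundary at finite distance, M.~Anderson \cite{A1} showed that one obtains an elliptic problem by prescribing the conformal class of the induced metric $g^\intercal$ and the mean curvature $H$. We call this pair the \emph{Anderson data} of $g$.

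The theory of this problem is mostly local. Z.~An and L.-H.~Huang \cite{AH} proved that, in dimension three and under a condition on the fundamental group, the Anderson data are local coordinates near a generic Einstein metric. Anderson \cite{A4} studied the local parametrization of metrics with minimal boundary. He raised the global question of properness in \cite{A1} and pursued it for $H>0$ in \cite{A2}. In \cite{A3} he showed that immersed surfaces with controlled data can develop branch points, and he obtained branched spheres with $H$ prescribed up to an affine function.

The known global parametrizations at finite distance rely on convexity. Labourie \cite{Labourie} and Schlenker \cite{Schlenker} proved that hyperbolic metrics with strictly convex boundary are parametrized by their induced metrics. Dular and Schlenker \cite{DS} recently proved uniqueness for convex cores. In this paper we obtain a global theory assuming only \emph{mean} convexity.

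Let $\Omega$ be a compact, connected, oriented three-manifold with nonempty boundary $\Sigma$, which may be disconnected. We assume throughout that the interior of $\Omega$ carries a convex cocompact hyperbolic metric. By Thurston's theorem, this means that $\Omega$ is irreducible and $\pi_1(\Omega)$ contains no $\mathbb Z^2$. The ball and the solid torus are allowed and count as handlebodies. A \emph{hyperbolic metric} on $\Omega$ is a metric with $\Ric_g=-2g$ that is smooth up to $\Sigma$. Its holonomy is not assumed to be discrete. With $\nu$ the outward unit normal, we put $A=\nabla\nu$ and $H=\tr A$, so that horoballs have $H=2$.

Let $\mathscr D$ be the group of diffeomorphisms of $\Omega$ that fix $\Sigma$ pointwise. We consider the moduli spaces
\[
\M=\{g \mbox{ hyperbolic}: H\ge 0\}/\mathscr D,\qquad \M_+=\{g \mbox{ hyperbolic}: H> 0\}/\mathscr D
\]
with the $C^\infty$ topology. Fix an area form on $\Sigma$, and represent each conformal class by the metric $\gamma$ with that area form. Define the \emph{boundary map}
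\[
\Theta(g)=(\gamma,\rho),\qquad\mbox{where}\quad g^\intercal=e^{2\varphi}\gamma,\quad \rho=He^{\varphi}.
\]
It sends $\M$ into the space $\B$ of smooth pairs $(\gamma,\rho)$ with $\rho\ge0$, and it is unchanged when $g$ is rescaled. When $H>0$, the pair $\Theta(g)$ is equivalent to the Riemannian metric $H^2g^\intercal=\rho^2\gamma$.

We call $(\gamma,\rho)$ \emph{exceptional} if $\rho\equiv0$, $\Omega$ is an interval bundle over a closed surface, and the involution of $\Sigma$ exchanging the ends of the intervals is homotopic to a conformal map of $(\Sigma,\gamma)$. For $\Omega=S\times[0,1]$, the last condition says that the two boundary components give the same point of Teichm\"uller space.

\begin{Theorem}\label{th:main}
The map $\Theta:\M\to\B$ is a homeomorphism onto an open subset. Moreover:
\begin{enumerate}
\item If $\Omega$ is not a handlebody, the image contains every pair that is not exceptional. In particular, $g\mapsto H^2g^\intercal$ is a homeomorphism from $\M_+$ onto the space of all Riemannian metrics on $\Sigma$.
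\item If $\Omega$ is a handlebody and $\rho>0$, there is $t_0\ge0$ such that, for $t>0$, the pair $(\gamma,t\rho)$ is in the image if and only if $t>t_0$. If $t_0>0$, then $(\gamma,t_0\rho)$ is the data of a flat metric on $\Omega$.
\end{enumerate}
\end{Theorem}

In these global coordinates, Anderson's problem becomes a fixed point problem for one scalar function, which we solve.

\begin{Theorem}\label{th:anderson}
Let $[\gamma]$ be a conformal class and $H$ a smooth function on $\Sigma$ with $0\le H<2$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\Omega$ is not a handlebody, and $(\gamma,H)$ is not exceptional;
\item[(b)] $\Omega$ is a handlebody, and $[\gamma]$ is induced by some hyperbolic metric with minimal boundary.
\end{enumerate}
Then there is a hyperbolic metric on $\Omega$ with Anderson data $([\gamma],H)$. If $\Omega$ is a handlebody of genus at least two and \textup{(b)} fails, then $[\gamma]$ is induced by a flat metric with nonnegative boundary mean curvature.
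\end{Theorem}

The constant $2$ is sharp in case (a). Indeed, $\pi_1(\Omega,\Sigma)$ is then nontrivial, and the second variation of a shortest nontrivial arc, with length $L$ and ends $x,y$, gives $H(x)+H(y)\le 4\tanh(L/2)<4$. Some hypothesis is needed for handlebodies, since the Gauss--Bonnet theorem excludes $0\le H<2$ on the ball and on the solid torus. We do not know when the solution in Theorem~\ref{th:anderson} is unique if $H\not\equiv0$.

For constant $H$ we obtain versions of the Ahlfors--Bers theorem at finite distance.

\begin{Corollary}
\begin{enumerate}
\item If $\Omega$ is neither a handlebody nor an interval bundle over a closed surface, every conformal class on $\Sigma$ is induced by a hyperbolic metric with minimal boundary, unique modulo $\mathscr D$.
\item Let $c_0,c_1$ be points in the Teichm\"uller space of a closed surface $S$ of genus at least two. Let $H\in[0,2)$, and assume $c_0\ne c_1$ if $H=0$. Then $S\times[0,1]$ carries a hyperbolic metric whose boundary surfaces have constant mean curvature $H$ and conformal structures $c_0,c_1$.
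\end{enumerate}
\end{Corollary}

\subsection{Outline of the argument and organization of the paper}

As in \cite{Labourie, Schlenker}, we use the continuity method. Each step needs a substitute for convexity.

In Section~\ref{se:bochner}, we show that $\Theta$ is a local homeomorphism at every metric with $H>-2$. We represent a deformation by a harmonic one-form with values in a flat bundle, following Hodgson and Kerckhoff \cite{HK}. The new point is a complex boundary condition for this representative, under which the traceless part of $A$ drops out of the Bochner formula. The remaining boundary term singles out $\rho$. This quantity is the mean curvature half-density of Kamberov, Pedit and Pinkall \cite{KPP}. It also appears in the spinorial rigidity theorem of Hijazi and Montiel \cite{HM}, and it belongs to the family of boundary conditions considered in \cite{LSW}.

In Section~\ref{se:boundary}, we prove a Harnack inequality for $e^\varphi$. It says that the branch points of \cite{A3} cannot form on the boundary of a mean convex manifold, and the proof uses a least area disk inside $\Omega$. We also show that large data force the boundary to be convex.

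In Section~\ref{se:interior}, the Bochner formula is used again to keep closed geodesics from shrinking along a path of solutions. In Section~\ref{se:proofs}, we deform any solution to a convex one, where the Ahlfors--Bers theory applies, and we prove the theorems.

\section{A Bochner-type identity and infinitesimal rigidity}\label{se:bochner}

\subsection{The setup}

Let $g$ be hyperbolic and let $E=T\Omega\otimes\mathbb C$. Extend the inner product and the cross product complex bilinearly. The connection
\[
D_Xs=\nabla_Xs+iX\times s
\]
preserves both products, and it is flat because $g$ has curvature $-1$. We use positive orthonormal frames $e_1,e_2,e_3$, with $e_3=\nu$ along $\Sigma$, and we put $JX=\nu\times X$ on $T\Sigma$.

For an $E$-valued one-form $c$, write $c_{jl}=c(e_j)\cdot e_l$ and
\[
\tr c=\sum c_{jj},\qquad \vect c=\sum e_j\times c(e_j),\qquad (e\times c)(X,Y)=X\times c(Y)-Y\times c(X).
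\]
Thus $c$ is symmetric if and only if $\vect c=0$. We have $d^Dc=d^\nabla c+i\,e\times c$ and
\begin{equation}\label{eq:exc}
(e\times c)(e_1,e_2)=(c_{11}+c_{22})e_3-c_{13}e_1-c_{23}e_2.
\end{equation}
Also $\tr Ds=\Div s$ and $\vect Ds=\curl s-2is$. Since $D$-closed forms are locally exact,
\begin{equation}\label{eq:compat}
\Div(\vect c)=-2i\tr c\qquad\mbox{whenever } d^Dc=0.
\end{equation}

Let $h$ be a smooth symmetric tensor with $\Ric'(h)+2h=0$. A dot denotes the derivative at $\tau=0$ along $g_\tau=g+2\tau h$. Write $h^\intercal=ug^\intercal+k$ with $k$ traceless. Then $u=\dot\varphi$ and $k=\frac12e^{2\varphi}\dot\gamma$. Set
\begin{equation}\label{eq:mu}
\mu=\dot H+uH+\langle k,A\rangle=e^{-\varphi}\dot\rho+\langle k,A\rangle.
\end{equation}

Choose bundle isometries $P_\tau:(T\Omega,g_\tau)\to(T\Omega,g)$ with $P_0=\mathrm{Id}$, such that $P_\tau$ preserves $T\Sigma$ and $\dot P=u+k$ on $T\Sigma$. Transported by $P_\tau$, the connection $D$ of $g_\tau$ takes the form $\nabla^\tau_X+i(P_\tau X)\times$. Its derivative in $\tau$ is $a(X)\times$ for an $E$-valued one-form $a$. The symmetric part of $\Im a$ is $h$. In dimension three the Ricci tensor determines the curvature, so the equation for $h$ gives $d^Da=0$.

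For $X$ tangent to $\Sigma$, the operator $\nabla^\tau_X$ is the sum of the intrinsic connection and $(JA_\tau P_\tau X)\times$, where $A_\tau$ is the transported shape operator. We differentiate this, using the formula for the conformal change of the intrinsic connection, and obtain
\begin{equation}\label{eq:a}
a(X)=JBX+i(uX+kX)+\langle J\nabla u+\epsilon,X\rangle\,\nu,\qquad B=\dot A+A(u+k).
\end{equation}
Here $\epsilon$ is linear in $\nabla k$, and $\dot A$ is symmetric with trace $\dot H$. In particular $\tr B=\mu$.

\begin{lemma}\label{le:gauge}
There is a smooth section $s$ of $E$ such that $b=a+Ds$ is symmetric and traceless, and such that $s|_\Sigma=v+f\nu$ with $v$ tangential and $Jv=-iv$.
\end{lemma}

\begin{proof}
Consider the Dirac-type system for $s$ and a complex function $p$:
\[
\curl s-2is+\nabla p=-\vect a,\quad \Div s=-\tr a\quad\mbox{in }\Omega,\qquad p=0,\quad Jv=-iv\quad\mbox{on }\Sigma.
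\]
There are four unknowns and two boundary conditions. In the half-space $x_3<0$, a decaying solution of the principal part is proportional to $e^{\zeta\cdot x}$ with $\zeta=(i\xi,|\xi|)$, and it satisfies $\zeta\times s+p\zeta=0$. If $p=0$, then $s$ is a multiple of $\zeta$, so $v$ is a multiple of the real vector $\xi$. The condition $Jv=-iv$ then forces $s=0$. Hence the problem is elliptic, and its cokernel is the kernel of the adjoint problem \cite{BB}.

For a solution of the homogeneous problem, taking the divergence gives $\Delta p=0$, so $p=0$ and $\curl s=2is$. Then
\[
4i\int_\Omega|s|^2=\int_\Omega(\curl s\cdot\bar s-s\cdot\curl\bar s)=\int_\Sigma Jv\cdot\bar v=-i\int_\Sigma|v|^2,
\]
so $s=0$. The boundary term in Green's formula is $\int_\Sigma(Jv\cdot\bar v'+p\bar f'-f\bar p')$. It shows that the adjoint problem is the complex conjugate of the original one. Thus the system has a smooth solution.

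For this solution, $\tr b=0$ and $\vect b=-\nabla p$. By \eqref{eq:compat}, $\Delta p=0$, so $p=0$.
\end{proof}

Taking symmetric parts of imaginary parts gives
\begin{equation}\label{eq:Imb}
\Im b=h+\tfrac12\mathscr L_{\Im s}\,g.
\end{equation}

\subsection{The identity}

For an $E$-valued one-form $c$, define the real two-form $\beta(c)=i\,c\wedge\bar c$, where the values are paired by the inner product. Note that $|\beta(c)|\le|c|^2$. If $d^Dc=0$, then \eqref{eq:exc} gives
\[
d\beta(c)=2\Re\big((e\times c)\wedge\bar c\big)=2\Big(|\tr c|^2-\sum c_{jl}\overline{c_{lj}}\Big)\,dv.
\]
In particular,
\begin{equation}\label{eq:bulk}
d\beta(b)=-2|b|^2\,dv.
\end{equation}

\begin{proposition}[Bochner-type identity]\label{pr:bochner}
With the notation above,
\begin{equation}\label{eq:bochner}
\int_\Omega|b|^2+\int_\Sigma\Big((4+H)|f|^2+\big(1+\tfrac H2\big)|v|^2\Big)=\int_\Sigma\mu\,(u-2\Im f)+\mathcal E,
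\end{equation}
where $|\mathcal E|\le C\|k\|_{C^1}\big(\|a\|_{H^{-1}(\Sigma)}+\|s\|_{L^2(\Sigma)}\big)$. Here $a$ is pulled back to $\Sigma$, and $C$ depends only on bounds for $(g^\intercal,A)$. Moreover, the volume $V$ of $\Omega$ satisfies the Schl\"afli formula
\begin{equation}\label{eq:schlafli}
\dot V=\tfrac12\int_\Sigma\mu.
\end{equation}
\end{proposition}

\begin{proof}
All computations take place on $\Sigma$, and $\Div$, $\curl$ are now intrinsic. If $c$ is $D$-closed, then $\overline{Ds}\wedge c=d(\bar s\cdot c)+2i\,\bar s\cdot(e\times c)$. We apply this to $c=a$ and to $c=Ds$, and we use \eqref{eq:bulk}, to get
\begin{equation}\label{eq:three}
-\int_\Omega|b|^2=\int_\Sigma\tfrac12\beta(a)+2\Re\int_\Sigma\bar s\cdot(e\times a)+\int_\Sigma\bar s\cdot(e\times Ds).
\end{equation}
For $c=Ds$, the relevant components are
\begin{gather*}
c_{11}+c_{22}=\Div v+Hf,\qquad c_{12}-c_{21}=\curl v-2if,\\
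c_{13}e_1+c_{23}e_2=\nabla f-Av-iJv.
\end{gather*}
By \eqref{eq:a}, $a_{12}-a_{21}=\mu$. Since $b$ is symmetric, $\curl v=2if-\mu$. Since $Jv=-iv$, we also have $\curl v=-\Div Jv=i\Div v$. Therefore
\begin{equation}\label{eq:divv}
\curl v=2if-\mu,\qquad \Div v=2f+i\mu.
\end{equation}

We evaluate the three terms of \eqref{eq:three}. By \eqref{eq:a}, the first integrand is $\mu u-\langle k,B\rangle$. Both $u$ and $B$ are components of $a$, so the term $\langle k,B\rangle$ can be put into $\mathcal E$.

For the second term, $a_{11}+a_{22}=2iu$ and $a_{13}e_1+a_{23}e_2=J\nabla u$, up to errors bounded by $C\|k\|_{C^1}$. Up to these errors, \eqref{eq:exc} and \eqref{eq:divv} give
\[
\int_\Sigma\bar s\cdot(e\times a)=\int_\Sigma(2iu\bar f-\bar v\cdot J\nabla u)=\int_\Sigma u\,(2i\bar f+\curl\bar v)=-\int_\Sigma\mu u.
\]

For the third term, $v$ is a multiple of $e_1+ie_2$. Hence $A(v,\bar v)=\frac H2|v|^2$ and $iJv\cdot\bar v=|v|^2$. Integrating by parts and using \eqref{eq:divv},
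\begin{align*}
\int_\Sigma\bar s\cdot(e\times Ds)&=\int_\Sigma\Big(2\Re(\bar f\Div v)+H|f|^2+A(v,\bar v)+iJv\cdot\bar v\Big)\\
&=\int_\Sigma\Big((4+H)|f|^2+2\mu\Im f+\big(1+\tfrac H2\big)|v|^2\Big).
\end{align*}
This proves \eqref{eq:bochner}. Finally, \eqref{eq:Imb} gives $\dot V=\int_\Omega\tr h=-\int_\Sigma\Im f$. Integrating the second equation of \eqref{eq:divv} yields \eqref{eq:schlafli}.
\end{proof}

\begin{corollary}[Infinitesimal rigidity]\label{co:rigid}
If $H>-2$, $\dot\gamma=0$ and $\dot\rho=0$, then $h=\mathscr L_Xg$ for some $X$ with $X|_\Sigma=0$.
\end{corollary}

\begin{proof}
Here $k=0$ and $\mu=0$. So $b=0$ and $s|_\Sigma=0$, and \eqref{eq:Imb} applies.
\end{proof}

\begin{remark}
If instead $\dot\gamma=0$ and $\dot H=0$, then $\mu=Hu$, and \eqref{eq:bochner} reads
\[
\int_\Omega|b|^2+\int_\Sigma\Big((4+H)(\Re f)^2+(4+2H)(\Im f)^2+\big(1+\tfrac H2\big)|v|^2-H(u-\Im f)^2\Big)=0.
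\]
Thus every hyperbolic metric with $-2<H\le0$ is infinitesimally rigid with respect to the Anderson data as well.
\end{remark}

\subsection{Harmonic gauge and local invertibility}

\begin{proposition}\label{pr:local}
The space $\M$ is Hausdorff, and $\Theta:\M\to\B$ is a local homeomorphism. A lift of a smooth path in $\B$ is locally represented by a smooth path of metrics.
\end{proposition}

\begin{proof}
Suppose $g_i\to g$ and $\phi_i^*g_i\to g'$ with $\phi_i\in\mathscr D$. Then the $\phi_i$ subconverge to an isometry in $\mathscr D$. So $\M$ is Hausdorff.

Fix $\bar g$ representing a point of $\M$, and let $\mathsf B=-\Div_{\bar g}+\frac12d\tr_{\bar g}$. Consider
\[
g\mapsto\Big(\Ric_g+2g+\tfrac12\mathscr L_{\mathsf Bg}\,g,\ \ \mathsf Bg|_\Sigma,\ \ \gamma,\ \ \rho\Big)
\]
on H\"older spaces. With $H$ in place of $\rho$, the linearization at $\bar g$ is elliptic of index zero, for any topology of $\Omega$ \cite[Section 3]{A1}, \cite[Section 2.3]{AH}. Passing from $H$ to $\rho$ multiplies the last component by a positive function and adds a compact term, so the index stays zero.

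We also use the following facts from \cite[Section 2.3]{AH}. Near $\bar g$, the first two components vanish exactly when $g$ is hyperbolic and $\mathsf Bg=0$, and the same holds for the linearization. Every metric near $\bar g$ can be put in the gauge $\mathsf Bg=0$ by a diffeomorphism near the identity that fixes $\Sigma$.

By Corollary~\ref{co:rigid}, a kernel element has the form $\mathscr L_X\bar g$ with $X|_\Sigma=0$. The gauge condition gives $\nabla^*\nabla X+2X=0$, so $X=0$. Hence the linearization is invertible. The inverse function theorem and elliptic regularity complete the proof.
\end{proof}

In particular, a lift of a path is determined by its initial point. Also, every point of $\M$ is a limit of points of $\M_+$.

\section{Boundary estimates}\label{se:boundary}

Let $\gamma$ be any metric conformal to $g^\intercal$, and define $\varphi$ and $\rho$ as before. The Gauss equation reads
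\[
\Delta_\gamma\varphi=K_\gamma+e^{2\varphi}\big(1+\tfrac12|\mathring A|^2\big)-\tfrac14\rho^2.
\]
Evaluating it at a maximum of $\varphi$ gives
\begin{equation}\label{eq:upper}
\max e^{2\varphi}\le\tfrac14\max\rho^2+\max|K_\gamma|.
\end{equation}

We represent the space form of curvature $-\kappa^2$ by its projective model, the ball of radius $1/\kappa$ in $\mathbb R^3$. Its geodesics are straight, and its metric tends to the Euclidean one as $\kappa\to0$. On an isothermal disk in $\Sigma$, where $\gamma=e^{2\lambda}|dz|^2$, the developing map restricts to a conformal immersion $F$. We normalize it by $F(0)=0$. It satisfies
\begin{equation}\label{eq:F}
\Delta F+\Gamma(F)(dF,dF)=-\rho e^{\lambda}\,\frac{F_x\times F_y}{|F_x|},\qquad |F_x|=e^{\varphi+\lambda},
\end{equation}
where the Christoffel symbols, the norm and the cross product are those of the target. Upper bounds for $\varphi$ and $\rho$ therefore give interior $W^{2,p}$ bounds for $F$, for every $p<\infty$. Where $\varphi$ is also bounded below, Schauder estimates apply.

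\subsection{A Harnack inequality}

Fix $\alpha\in(0,1)$.

\begin{proposition}\label{pr:harnack}
Let $g\in\M$ have data $(\gamma,\rho)$, with $\gamma$ in a fixed compact set and $\rho\le R$. Let $\Sigma'$ be a component of $\Sigma$ and let $\kappa=\max_{\Sigma'}e^\varphi$. Then
\[
\min_{\Sigma'}e^\varphi\ge C^{-1}\kappa,\qquad \|\varphi-\log\kappa\|_{C^{0,\alpha}(\Sigma')}\le C,
\]
where $C$ depends only on $R$ and the compact set. For each $j\ge0$, a further bound on $\|\rho\|_{C^{j,\alpha}}$ gives bounds on $\|\varphi-\log\kappa\|_{C^{j+1,\alpha}(\Sigma')}$ and $\|\kappa^{-1}A\|_{C^{j,\alpha}(\Sigma')}$.
\end{proposition}

\begin{proof}
By \eqref{eq:upper}, $\kappa$ is bounded. Replace $g$ by $\kappa^{-2}g$. This metric has curvature $-\kappa^2$, the same $\rho$, and $\max_{\Sigma'}e^\varphi=1$. All assertions then follow from \eqref{eq:F} once $\min_{\Sigma'}e^\varphi$ is bounded below. By approximation we may assume $H>0$. Suppose that $\min_{\Sigma'}e^{\varphi_i}\to0$ along a sequence $g_i$.

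\emph{Step 1: a branch point.} Pass to a subsequence so that $\gamma_i$ and $\kappa_i$ converge, $e^{\varphi_i}\to\psi$ uniformly on $\Sigma'$, and $F_i\to F$ in $C^1$ in converging isothermal charts. Then $\max\psi=1$, and $\psi$ has a zero.

The limit $F$ is weakly conformal and satisfies $|\Delta F|\le C|dF|$. By the Hartman--Wintner theorem \cite{HW}, near any point such a map is either constant or satisfies $F_z=cz^{m-1}+o(|z|^{m-1})$ with $c\ne0$. Since $\Sigma'$ is connected and $\psi\not\equiv0$, the second case holds everywhere. Centre the chart at a zero of $\psi$, so that $m\ge2$. Conformality gives $c\cdot c=0$.

Now rescale the domain and the target by factors that tend to infinity slowly enough, and apply an orthogonal transformation. We obtain disks $\Delta_i\subset\Sigma'$, identified with $\{|z|\le1\}$, on which
\[
F_i\to(z^m,0)\quad\mbox{in }C^1.
\]
Here we use coordinates $(\xi,y)\in\mathbb C\times\mathbb R$ on the target, and the target metrics converge to the Euclidean metric.

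\emph{Step 2: a least area disk.} The boundary of $\Omega$ is strictly mean convex. By a theorem of Meeks and Yau \cite{MY}, the null-homotopic curve $\partial\Delta_i\subset\Sigma$ bounds a properly embedded least area disk $S_i$. Since $\Omega$ is irreducible, $S_i\cup\Delta_i$ bounds a ball $W_i$, and $F_i$ extends to a developing map of $W_i$.

The image of $S_i$ lies in the convex hull of $F_i(\partial\Delta_i)$. The function $y$ has no interior extremum on $W_i$. Hence $|y|\le\delta_i$ on $W_i$, where $\delta_i\to0$.

By Schoen's estimate \cite{Schoen}, the curvature of a stable two-sided minimal surface is bounded at any definite distance from its boundary. So $S_i$ has uniformly bounded curvature over $\{|\xi|\le3/4\}$. As it lies in a thin slab, its tangent planes over $\{|\xi|\le1/2\}$ are nearly horizontal. Thus $\xi$ is a proper local diffeomorphism from $S_i'=S_i\cap\{|\xi|\le1/2\}$ to the disk $\{|\xi|\le1/2\}$. It is therefore injective on each component of $S_i'$.

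\emph{Step 3: counting sheets.} For large $i$, the set $C_i=\Delta_i\cap\{|\xi|=1/2\}$ is a single circle, which $\xi$ maps with degree $m$ onto $\{|\xi|=1/2\}$. Along $C_i$ the disk $\Delta_i$ is nearly horizontal. After a reflection, we may assume that the upward direction points into $W_i$ there.

From each point of $C_i$, follow the vertical line upward in $W_i$ until it first returns to $\partial W_i$. It cannot return to $\Delta_i$, because the only points of $\Delta_i$ over $\{|\xi|=1/2\}$ are those of $C_i$, where upward lines enter $W_i$. So it meets $S_i'$, and it does so transversally. This defines a continuous map $C_i\to S_i'$ that preserves $\xi$. The map is injective, since the lines can be followed backward. Its image lies in one component of $S_i'$, so $\xi$ is injective on $C_i$. This contradicts $m\ge2$.
\end{proof}

\subsection{Area and collar}

\begin{lemma}\label{le:area}
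If $\Omega$ is not a handlebody and $g\in\M$, then each component of $\Sigma$ has area at least $\pi$.
\end{lemma}

\begin{proof}
We may assume $H>0$. We minimize area in the isotopy class of a component $\Sigma'$ and use the results of Meeks, Simon and Yau \cite[Theorem 1, Section 6 and Proposition 1]{MSY}. The infimum is positive because $\Omega$ is not a handlebody. One then obtains a closed embedded minimal surface $S$, possibly one-sided, with $|S|\le|\Sigma'|$, which satisfies the stability inequality $\int_S(|A_S|^2-2)\le0$. By the Gauss--Bonnet theorem,
\[
0<-2\pi\chi(S)=\int_S\big(1+\tfrac12|A_S|^2\big)\le2|S|.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:collar}
Let $g_i$ be metrics on $\Omega$ of bounded constant curvature with $H_i\ge0$. Suppose that $(g_i^\intercal,A_i)$ converges smoothly to a metric and a symmetric tensor on $\Sigma$. If the limit of $\Theta(g_i)$ is not exceptional, then the normal injectivity radius of $\Sigma$ is bounded below.
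\end{lemma}

\begin{proof}
The focal distance is bounded below. So we can attach an outer collar of fixed width $\delta$, with the constant curvature metric determined by $(g_i^\intercal,A_i)$. For $x\in\Sigma$, pull $\Sigma$ back by $\exp_x$ to the ball of radius $\delta$ in the space form. The preimage is a properly embedded surface whose second fundamental form is bounded with all its derivatives. Hence the sheets that pass near the centre are disjoint, ordered graphs over a disk of fixed size, with uniform smooth bounds.

Let $w_i(x)$ be the time at which the inward normal geodesic from $x$ first returns to $\Sigma$. If the conclusion fails, then $w_i(x_i)\to0$ along a subsequence, for some $x_i\to x$. On a neighborhood of $x$ of fixed size, $w_i$ is the height of the next sheet. Any limits of the two sheets touch at $x$, and the mean curvature vector of each points weakly toward the other. By the strong maximum principle, they coincide and are minimal. So $w_i\to0$ smoothly on this neighborhood, and, by iteration, on the whole component containing $x$.

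The normal segments of length $w_i$ from this component sweep out an open and closed subset of $\Omega$. Thus all of $\Omega$ lies between adjacent sheets, and $H_i\to0$ on $\Sigma$. The points equidistant from adjacent sheets form a closed surface. The manifold $\Omega$ is an interval bundle over it, each fibre consisting of the two shortest segments to $\Sigma$. The involutions exchanging the ends of the fibres subconverge to an isometry of the limit metric. So the limit of $\Theta(g_i)$ is exceptional, a contradiction.
\end{proof}

\subsection{Large data}

\begin{proposition}\label{pr:large}
Let $\mathcal K$ be a compact set of Riemannian metrics on $\Sigma$. There is $T$ with the following property. If $g\in\M_+$ and $H^2g^\intercal\in t^2\mathcal K$ for some $t\ge T$, then both principal curvatures of $\Sigma$ lie in $[\frac12,\frac32]$ everywhere.
\end{proposition}

\begin{proof}
Take any sequence of such metrics with $t_i\to\infty$, and any points $x_i\in\Sigma$. Applying \eqref{eq:upper} with $\gamma=H_i^2g_i^\intercal$ and $\rho=1$ gives $H_i^{-1}\le\frac12+o(1)$.

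Choose isothermal coordinates centred at $x_i$, on disks exhausting $\mathbb C$, in which $H_i^2g_i^\intercal\to|dz|^2$ smoothly on compact sets. With respect to $|dz|^2$, we have $\rho_i\to1$ and $e^{\varphi_i}\le\frac12+o(1)$ on compact sets. By \eqref{eq:F}, a subsequence of $e^{\varphi_i}$ converges locally uniformly to some $\psi$ with $0\le\psi\le\frac12$. Lemma~\ref{le:spinor} gives
\[
\int_{\mathbb C}\big(\tfrac12-\psi\big)\chi^2\le2\int_{\mathbb C}|\nabla\chi|^2\qquad\mbox{for all }\chi\in C_c^\infty(\mathbb C).
\]
Logarithmic cutoff functions show that $\psi\equiv\frac12$. By \eqref{eq:F}, the convergence is then smooth. So at $x_i$ we have $H_i\to2$, and the Gauss curvature of $g_i^\intercal$ tends to zero. By the Gauss equation, both principal curvatures tend to $1$.
\end{proof}

\section{Interior estimates and continuation}\label{se:interior}

Let $d$ be the distance to $\Sigma$. We say that a family of metrics has \emph{uniform collars} if, for some $\delta>0$, the normal exponential map embeds $\Sigma\times[0,4\delta]$, and the metrics induced there form a precompact family in $C^\infty$. For such a family with constant curvature in $[-1,0]$,
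\begin{equation}\label{eq:BG}
\vol B_\delta(x)\ge c\,e^{-2d(x)}\qquad\mbox{if }d(x)>3\delta.
\end{equation}
To see this, take $y$ with $d(y)=\delta$ on a shortest segment from $x$ to $\Sigma$. The ball $B_{\delta/2}(y)$ has definite volume. It is contained in $B_{d(x)-\delta/2}(x)$, which does not reach $\Sigma$. The Bishop--Gromov inequality now gives \eqref{eq:BG}.

We use the Cheeger--Gromov theorem in the following form. Consider a sequence of metrics of bounded constant curvature with uniform collars, bounded volume, and injectivity radius bounded below on $\{d\ge\delta\}$. Then a subsequence converges smoothly modulo $\mathscr D$. The diffeomorphisms can be taken in $\mathscr D$ because they can be chosen to respect the collar coordinates.

\begin{proposition}[Continuation]\label{pr:cont}
Let $z_\tau$, $0\le\tau\le1$, be a smooth path in $\B$ such that $z_1$ is not exceptional. Let $g_\tau\in\M$ be a lift on $[0,1)$. If the areas of the components of $\Sigma$ are bounded below along $g_\tau$, then the lift extends to $\tau=1$.
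\end{proposition}

\begin{proof}
By \eqref{eq:upper}, Proposition~\ref{pr:harnack} and Lemma~\ref{le:collar}, the metrics $g_\tau$ have uniform collars. For each $\tau$, apply Section~\ref{se:bochner} to $h=\frac12\partial_\tau g_\tau$. By \eqref{eq:mu}, $k$ and $\mu$ are bounded in $C^\infty$. So the volume is bounded, by \eqref{eq:schlafli}. All constants below are independent of $\tau$.

\emph{Step 1: an $L^2$ bound.} Extend an $E$-valued one-form $\theta$ from $\Sigma$ to the collar, using a cutoff function. Then $\int_\Sigma b\wedge\theta=-\int_\Omega b\wedge d^D\theta$. Hence the pullback of $b$ to $\Sigma$ is bounded in $H^{-1}(\Sigma)$ by $C\|b\|_{L^2(\Omega)}$. Since $a=b-Ds$,
\[
\|a\|_{H^{-1}(\Sigma)}\le CN,\qquad\mbox{where } N=\|b\|_{L^2(\Omega)}+\|s\|_{L^2(\Sigma)}.
\]
Now \eqref{eq:bochner} gives $N^2\le CN$. Thus $\|b\|_{L^2(\Omega)}\le C$.

\emph{Step 2: a pointwise bound.} For $r>0$, multiply \eqref{eq:bulk} by the Lipschitz function $\min(e^{2d},e^{2r})-1$, which vanishes on $\Sigma$, and integrate by parts. Since $|\beta(b)|\le|b|^2$, we get
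\[
\int_\Omega\big(\min(e^{2d},e^{2r})-1\big)|b|^2\le\int_{\{d<r\}}e^{2d}|b|^2.
\]
It follows that
\begin{equation}\label{eq:decay}
\int_{\{d>r\}}|b|^2\le e^{-2r}\int_\Omega|b|^2\le Ce^{-2r}.
\end{equation}

Let $d(x)>3\delta$. Consider the local isometry $\exp_x$ on the ball $\tilde B_{3\delta}\subset\mathbb H^3$, and let $n$ be the number of preimages of $x$ in $\tilde B_{2\delta}$. By path lifting, each point of $B_\delta(x)$ has at most $n$ preimages in $\tilde B_\delta$, and at least $n$ in $\tilde B_{3\delta}$. In particular $n\vol B_\delta(x)\le C$.

On symmetric traceless forms the operator $d^D$ has injective symbol. The interior elliptic estimate on $\tilde B_\delta$ therefore gives
\[
|b(x)|^2\le Cn\int_{B_\delta(x)}|b|^2\le\frac{C}{\vol B_\delta(x)}\int_{\{d>d(x)-\delta\}}|b|^2\le C.
\]
In the last step, the exponential factors in \eqref{eq:BG} and \eqref{eq:decay} cancel.

\emph{Step 3: short loops.} Let $\ell(\tau)\in(0,\infty]$ be the infimum of the lengths of noncontractible loops in $(\Omega,g_\tau)$. When finite, it is locally Lipschitz in $\tau$. There is $\ell_0>0$ such that every loop of length less than $\ell_0$ that meets $\{d\le3\delta\}$ is contractible. So if $\ell<\ell_0$, then $\ell$ is attained by a closed geodesic $\sigma$ in $\{d>3\delta\}$. A Lie derivative does not change the length of a closed geodesic to first order. Hence, by \eqref{eq:Imb}, for almost every such $\tau$,
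\[
\dot\ell=\int_\sigma\Im b(\sigma',\sigma')\ge-C\ell.
\]
Thus $\ell$ is bounded below. Every geodesic loop has nontrivial holonomy, so it is noncontractible. Therefore the injectivity radius is bounded below on $\{d\ge\delta\}$.

Along some sequence $\tau_i\to1$, the metrics $g_{\tau_i}$ now converge in $\M$ to a point over $z_1$. Let $\Psi$ be the local inverse of $\Theta$ at that point. For large $i$ we have $g_{\tau_i}=\Psi(z_{\tau_i})$. By uniqueness of lifts, $g_\tau=\Psi(z_\tau)$ on $[\tau_i,1)$, and the lift extends.
\end{proof}

By Lemma~\ref{le:area}, the area hypothesis can fail only for handlebodies. We describe what happens in that case.

\begin{lemma}[Flat limits]\label{le:flat}
Let $\Omega$ be a handlebody. Let $g_i\in\M$ satisfy $\Theta(g_i)\to(\gamma,\rho)$ and $|\Sigma|_{g_i}\to0$. Assume that $\rho>0$ or that the genus is at least two. Then $(\gamma,\rho)$ is the data of a flat metric on $\Omega$, and $\vol(\Omega,g_i)\to0$ along a subsequence.
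\end{lemma}

\begin{proof}
By Proposition~\ref{pr:harnack}, $\kappa_i=\max e^{\varphi_i}\to0$, and the boundary forms of $\hat g_i=\kappa_i^{-2}g_i$ subconverge smoothly. A handlebody is not an interval bundle over a closed surface. So the $\hat g_i$ have uniform collars, by Lemma~\ref{le:collar}.

The limiting second fundamental form $A$ is not identically zero, either because $\rho>0$ or by the Gauss--Bonnet theorem. Hence $\Delta+|A|^2$ has a positive eigenfunction $\zeta$ with positive eigenvalue. Push $\Sigma$ inward by a small fixed multiple of $\zeta$. For large $i$, the resulting surface has mean curvature at least some $c>0$ with respect to $\hat g_i$. The curvature of $\hat g_i$ tends to zero, so the Riccati comparison bounds the distance from this surface, and hence bounds $d$ and the volume.

By \eqref{eq:BG} and the Cheeger--Gromov--Taylor estimate, the injectivity radius is bounded below on $\{d\ge\delta\}$. So $\hat g_i$ subconverges modulo $\mathscr D$ to a flat metric with data $(\gamma,\rho)$. Finally, $\vol(\Omega,g_i)=\kappa_i^3\vol(\Omega,\hat g_i)\to0$.
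\end{proof}

\begin{corollary}\label{co:increase}
Let $g\in\M$ have data $(\gamma,\rho_0)$, and let $\rho_1\ge\rho_0$ with $\rho_1\not\equiv0$. If $\Omega$ is a ball or a solid torus, assume $\rho_0>0$. Then the segment from $(\gamma,\rho_0)$ to $(\gamma,\rho_1)$ lifts to a path starting at $g$, and the volume is nondecreasing along it.
\end{corollary}

\begin{proof}
On the maximal interval of the lift, $\dot V=\frac12\int_\Sigma e^{-\varphi}\dot\rho\ge0$ by \eqref{eq:schlafli}. So the boundary areas are bounded below, by Lemma~\ref{le:area} or Lemma~\ref{le:flat}. The conclusion follows from Propositions~\ref{pr:local} and~\ref{pr:cont}.
\end{proof}

\section{Proofs of Theorems~\ref{th:main} and~\ref{th:anderson}}\label{se:proofs}

\subsection{Deformation to convex boundary}

For $g\in\M_+$ with data $(\gamma,\rho)$ and for $t\ge1$, let $R_tg$ be the endpoint of the lift from $g$ to $(\gamma,t\rho)$, given by Corollary~\ref{co:increase}. For a local homeomorphism of Hausdorff spaces, the lifts of a continuous family of paths depend continuously on the parameter, provided that they all exist and that their initial points do. So $R_t:\M_+\to\M_+$ is continuous. It is injective by uniqueness of lifts.

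\begin{lemma}\label{le:connected}
The space $\M_+$ is nonempty and path connected.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:large}, $R_tg$ has strictly convex boundary for large $t$. So it suffices to show that metrics with strictly convex boundary exist and can be joined to each other. This is classical; compare \cite[Section 8]{Schlenker}. We recall the argument, keeping track of the boundary parametrization.

In a convex cocompact manifold, a metric $\gamma^*$ in the conformal class at infinity determines the Epstein surfaces of $e^{2r}\gamma^*$ \cite{Epstein}. For large $r$ they are strictly convex, bound a compact core, and are parametrized by the conformal boundary. This gives existence.

Conversely, let $g_0$ and $g_1$ have strictly convex boundary. Each extends along its outward normals to a convex cocompact manifold $M_j$. The normals identify $\Sigma$ with the conformal boundary of $M_j$, and the outer parallel surfaces are the Epstein surfaces of some metric $\gamma_j^*$.

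By Marden's isomorphism theorem \cite{Marden}, the two Kleinian groups are conjugate by a quasiconformal map that induces the identity of $\Sigma$. Scaling its Beltrami coefficient gives a smooth family $M_\tau$ from $M_0$ to $M_1$, with conformal boundaries parametrized by $\Sigma$ \cite{AB}. Join $\gamma_0^*$ to $\gamma_1^*$ by metrics $\gamma_\tau^*$ in the corresponding conformal classes. For a fixed large $r$, the Epstein surfaces of $e^{2r}\gamma_\tau^*$ give a path in $\M_+$. Its endpoints are joined to $g_0$ and $g_1$ through parallel surfaces.
\end{proof}

On $\M_+$ we regard $\Theta(g)$ as the metric $H^2g^\intercal$, so that $\Theta(R_tg)=t^2\Theta(g)$. Let $\mathcal K$ and $T$ be as in Proposition~\ref{pr:large}. Any solution with data in $T^2\mathcal K$ has $H\le3$, so its boundary areas are bounded below. By Proposition~\ref{pr:cont},
\begin{equation}\label{eq:lift}
\mbox{every smooth path in $T^2\mathcal K$ lifts from every point over its initial point.}
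\end{equation}

\subsection{Proof of Theorem~\ref{th:main}}

\emph{Injectivity.} First let $g_0,g_1\in\M_+$ have the same data. Join them by a path $g_\sigma$ in $\M_+$, and put
\[
z(\sigma,\tau)=(1-\tau)\,\Theta(g_\sigma)+\tau\,\Theta(g_0),\qquad 0\le\sigma,\tau\le1.
\]
The image $\mathcal K$ of $z$ is a compact set of metrics. Choose $T\ge1$ as in \eqref{eq:lift}. For each $\sigma$, lift the segment $T^2z(\sigma,\cdot)$ starting from $R_Tg_\sigma$. The endpoint depends continuously on $\sigma$ and lies in the discrete fibre over $T^2\Theta(g_0)$. So it does not depend on $\sigma$. For $\sigma=0$ and $\sigma=1$ the segment is constant. Hence $R_Tg_0=R_Tg_1$, and therefore $g_0=g_1$.

Now suppose that two distinct points of $\M$ have the same data $(\gamma,\rho)$. By Proposition~\ref{pr:local}, for small $\varepsilon>0$ there are two distinct points of $\M_+$ with data $(\gamma,\rho+\varepsilon)$, which we have just excluded. So $\Theta$ is an injective local homeomorphism, that is, a homeomorphism onto an open subset of $\B$.

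\emph{The image.} Let $\rho>0$ and pick any $g_*\in\M_+$. Let $\mathcal K$ be the segment of metrics from $\Theta(g_*)$ to $\rho^2\gamma$. By \eqref{eq:lift}, applied from $R_Tg_*$, the pair $(\gamma,T\rho)$ is in the image for large $T$.

Suppose that $\Omega$ is not a handlebody, and let $(\gamma,\rho)\in\B$ be any pair that is not exceptional. For a large constant $T$, the pair $(\gamma,T)$ is in the image. The segment from $(\gamma,T)$ to $(\gamma,\rho)$ contains no exceptional pair. It lifts, by Lemma~\ref{le:area} and Proposition~\ref{pr:cont}. This proves Item (1).

Suppose that $\Omega$ is a handlebody and $\rho>0$. The set of $t>0$ for which $(\gamma,t\rho)$ is in the image is nonempty and open. By Corollary~\ref{co:increase}, it is an interval $(t_0,\infty)$. If $t_0>0$, the lift of this ray does not extend to $t_0$. By Proposition~\ref{pr:cont}, the boundary area tends to zero along some sequence $t_i\to t_0$. Lemma~\ref{le:flat} then gives Item (2). \qed

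\subsection{Proof of Theorem~\ref{th:anderson}}

If $H\equiv0$, existence follows from Theorem~\ref{th:main} in case (a), and it is the hypothesis in case (b). So assume $H\not\equiv0$.

Every pair $(\gamma,\rho)\in\B$ with $\rho\not\equiv0$ is the data of a unique point of $\M$. In case (a) this is Theorem~\ref{th:main}. In case (b) the genus is at least two, and we use Corollary~\ref{co:increase} with $\rho_0=0$. Let $\varphi[\rho]$ be the conformal factor of this metric, and define
\[
\mathcal T\rho=He^{\varphi[\rho]}.
\]
By Theorem~\ref{th:main}, $\mathcal T$ is continuous in the $C^\infty$ topology. If $\mathcal T\rho=\rho$, then the metric with data $(\gamma,\rho)$ has mean curvature $\rho e^{-\varphi[\rho]}=H$. So we need a fixed point of $\mathcal T$.

Since $\max H<2$, we can choose $R\ge\max H$ with
\[
\max H\cdot\big(\tfrac14R^2+\max|K_\gamma|\big)^{1/2}\le R.
\]
By \eqref{eq:upper}, $\rho\le R$ implies $\mathcal T\rho\le R$. Using Proposition~\ref{pr:harnack}, choose constants $R_j\ge\|H\|_{C^{j,\alpha}}$ inductively, as follows. The bound $\rho\le R$ should imply $\|\mathcal T\rho\|_{C^{0,\alpha}}\le R_0$. The additional bound $\|\rho\|_{C^{j,\alpha}}\le R_j$ should imply $\|\mathcal T\rho\|_{C^{j+1,\alpha}}\le R_{j+1}$. The set
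\[
\mathcal C_0=\big\{\rho:\ 0\le\rho\le R,\ \ \|\rho\|_{C^{j,\alpha}}\le R_j\mbox{ for all }j\ge0\big\}
\]
is convex and compact in $C^\infty(\Sigma)$, and $\mathcal T$ maps $\mathcal C_0\setminus\{0\}$ into $\mathcal C_0$.

The boundary areas of the solutions with $\rho\in\mathcal C_0\setminus\{0\}$ are bounded below. In case (a) this is Lemma~\ref{le:area}. In case (b), Corollary~\ref{co:increase} shows that their volumes are at least that of the metric with minimal boundary, and we apply Lemma~\ref{le:flat}. By Proposition~\ref{pr:harnack}, there is $\varepsilon\in(0,1]$ such that $e^{\varphi[\rho]}\ge\varepsilon$ for all these $\rho$. Therefore $\mathcal T$ maps the compact convex set
\[
\mathcal C=\{\rho\in\mathcal C_0:\rho\ge\varepsilon H\}
\]
into itself. This set contains $H$ and does not contain $0$. The Schauder--Tychonoff theorem gives a fixed point.

For the last assertion, let $\Omega$ be a handlebody of genus at least two, and suppose that $(\gamma,0)$ is not in the image of $\Theta$. Apply the argument for Item (2) of Theorem~\ref{th:main} to the ray $(\gamma,t)$. Its lift does not extend to $t_0$, even if $t_0=0$. By Proposition~\ref{pr:cont} and Lemma~\ref{le:flat}, $(\gamma,t_0)$ is the data of a flat metric. \qed

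\appendix

\section{A spinorial inequality}

The following is a conformally covariant form of an estimate of Hijazi, Montiel and Rold\'an \cite{HMR}; see also \cite{HM}.

\begin{lemma}\label{le:spinor}
Let $g$ be hyperbolic with $H\ge0$. On a coordinate disk in $\Sigma$, write $g^\intercal=e^{2\varphi}|dz|^2$ and $\rho=He^\varphi$. Then every smooth real function $\chi$ with compact support in the disk satisfies
\[
\int\big(\tfrac12\rho-e^\varphi\big)\chi^2\,dx\,dy\le\int\frac{|\nabla\chi|^2}{\frac12\rho+e^\varphi}\,dx\,dy.
\]
\end{lemma}

\begin{proof}
Fix a spin structure on $\Omega$, with Dirac operator $\slashed D$. Along $\Sigma$, decompose a spinor as $\Psi=\Psi^++\Psi^-$, where $-i\nu\cdot\Psi^\pm=\pm\Psi^\pm$. Prescribing $\Psi^+$ is an elliptic boundary condition \cite{BB, HMR}. If $\slashed D\Psi=\pm\frac{3i}2\Psi$, Green's formula gives
\[
3\int_\Omega|\Psi|^2=\pm\int_\Sigma\big(|\Psi^+|^2-|\Psi^-|^2\big).
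\]
So the problem $\slashed D\Psi=\frac{3i}2\Psi$, $\Psi^+=0$ has no nonzero solution, and neither does its adjoint. We can therefore solve $\slashed D\Psi=\frac{3i}2\Psi$ with any prescribed $\Psi^+$.

Apply the Schr\"odinger--Lichnerowicz formula to the connection $\hat\nabla_X=\nabla_X+\frac i2X\cdot$. Since the scalar curvature is $-6$, we obtain
\[
0\le\int_\Omega|\hat\nabla\Psi|^2=\int_\Sigma\Big(2\Re\langle\slashed D_\Sigma\Psi^+,\Psi^-\rangle-\big(\tfrac H2-1\big)|\Psi^+|^2-\big(\tfrac H2+1\big)|\Psi^-|^2\Big),
\]
where $\slashed D_\Sigma$ is the intrinsic Dirac operator. Completing the square in $\Psi^-$ gives
\[
\int_\Sigma\big(\tfrac H2-1\big)|\Psi^+|^2\le\int_\Sigma\frac{|\slashed D_\Sigma\Psi^+|^2}{\frac H2+1}.
\]
Take $\Psi^+=e^{-\varphi/2}\chi\sigma$, where $\sigma$ is a unit positive spinor that is parallel for $|dz|^2$. By conformal covariance, $|\slashed D_\Sigma\Psi^+|=e^{-3\varphi/2}|\nabla\chi|$. The lemma follows.
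\end{proof}

\end{document}
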